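\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\V}{\mathbf{v}}
\newcommand{\Sm}{\mathsf{S}}
\newcommand{\trn}{\mathrm{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dg}{\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Edge universality with outliers]{A necessary and sufficient condition for edge universality of Wigner matrices with outliers}
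\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Edge universality, Tracy--Widom distribution, heavy tails, outliers}

\begin{abstract}
Let $H=N^{-1/2}(x_{ij})$ be a real symmetric or complex Hermitian Wigner matrix, with no moment assumption beyond the second. Lee and Yin showed that the largest eigenvalues of $H$ obey the Tracy--Widom law exactly when $s^4\p(|x_{12}|\ge s)\to0$. For heavier tails there are outliers, and we determine when the spectrum below them still ends in a Tracy--Widom edge. Discard one top eigenvalue for each pair $i<j$ with $|x_{ij}|>\sqrt N$. We prove that the discarded eigenvalues separate from the others, and the largest remaining ones obey the Tracy--Widom law around some centering, if and only if $s^4\p(s\le|x_{12}|\le s+s^{1/3})\to0$. We also find the exact condition for the centering to be $2$. For power-law tails the critical exponent is $10/3$ instead of $4$.
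\end{abstract}

\maketitle

\section{Background and Main result}

The local statistics of the eigenvalues of a large random matrix are expected to depend on its symmetry class alone. At the edge of the spectrum, they were computed for the Gaussian ensembles by Tracy and Widom \cite{TW1,TW2}. If $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues of the GOE ($\beta=1$) or the GUE ($\beta=2$), then for each fixed $k$,
\begin{equation}\label{TW}
\big(N^{2/3}(\lambda_{N-j+1}-2)\big)_{j=1}^k\ \Longrightarrow\ (a_j)_{j=1}^k ,
\end{equation}
where $a_1>a_2>\cdots$ is the Airy$_\beta$ point process. We call the law of the right side the Tracy--Widom distribution, and denote its distribution function by $F_{\beta,k}$.

In the direction of sufficient conditions, \eqref{TW} was extended to Wigner matrices with symmetric sub-Gaussian entries by Soshnikov \cite{S1}, and to general entries with subexponential decay by Erd\H{o}s, Yau and Yin \cite{EYY}. The decay assumption was weakened in \cite{EKYY2}. Lee and Yin \cite{LY} then proved that \eqref{TW} holds if and only if
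\begin{equation}\label{LYcrit}
\lim_{s\to\infty}s^4\p(|x_{12}|\ge s)=0 .
\end{equation}
The same criterion governs sample covariance matrices \cite{DY}, and it is the hypothesis of the recent operator limit in \cite{Kw}.

When \eqref{LYcrit} fails, large entries create outliers. For regularly varying tails of index $\alpha<4$, the largest eigenvalues have Poisson statistics \cite{S2,ABP}. For symmetric entries with $s^4\p(|x_{12}|>s)\to c>0$, Diaconu \cite{Di} confirmed the prediction of Biroli, Bouchaud and Potters \cite{BBP} that $\lambda_N$ converges to a deformed Fr\'echet law with an atom at $2$. Han \cite{Han} extended this to several eigenvalues and to other ensembles, and \cite{LLLXZ} studies outliers of sample correlation matrices. These results do not describe the eigenvalues near $2$ on the scale $N^{-2/3}$. The closest result on that scale that we know with infinite fourth moment is due to Bao, Lee and Xu \cite{BLX}. It gives the Tracy--Widom law for $\alpha>8/3$ for the \emph{smallest} eigenvalue of a covariance matrix, an edge at which large entries create no outliers.

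In this paper, we show that the Tracy--Widom edge of a Wigner matrix survives below the outliers well beyond \eqref{LYcrit}, and we find the exact condition for this. It reads
\begin{equation}\label{crit}
\lim_{s\to\infty}\Lambda(s)=0,\qquad \Lambda(s):=s^4\,\p\big(s\le|x_{12}|\le s+s^{1/3}\big).
\end{equation}
It allows the number of outliers to be as large as $N^{1/3-o(1)}$.

We work with the same class of matrices as \cite{LY}.

\begin{defn}\label{def:wigner}
A Wigner matrix is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix $H=H_N$ with entries $h_{ij}=N^{-1/2}x_{ij}$, where the $x_{ij}$, $1\le i\le j\le N$, are independent, their laws do not depend on $N$, and:
\begin{itemize}
\item the $x_{ij}$ with $i<j$ are copies of a variable $x$ with $\E x=0$ and $\E|x|^2=1$, and with $\E x^2=0$ if $\beta=2$;
\item the $x_{ii}$ are identically distributed, with mean zero and finite variance.
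\end{itemize}
Its eigenvalues are $\lambda_1\le\dots\le\lambda_N$. We set $\lambda_j=+\infty$ for $j>N$ and $\lambda_j=-\infty$ for $j<1$, and
$$r=r_N:=\#\{(i,j):i<j,\ |x_{ij}|>\sqrt N\}.$$
\end{defn}

\begin{defn}\label{def:edge}
A \emph{centering} is a deterministic sequence $L_N\to2$ with $L_{N+1}-L_N=O(N^{-2/3})$. We say that $H_N$ has a \emph{Tracy--Widom edge at $L_N$} if, for every fixed $k$,
\begin{equation}\label{edge}
\big(N^{2/3}(\lambda_{N-r-j+1}-L_N)\big)_{j=1}^k\ \Longrightarrow\ (a_j)_{j=1}^k,
\end{equation}
and $N^{2/3}(\lambda_{N-r+1}-L_N)\to+\infty$ in probability.
\end{defn}

Under \eqref{LYcrit}, we have $r=0$ with probability $1-o(1)$, and a Tracy--Widom edge at $2$ means \eqref{TW}. In general the position of the edge is given by
\begin{equation}\label{Theta}
\widehat L_N:=2+N^{-2/3}\re\Theta(\sqrt N),\qquad \Theta(s):=s^{4/3}\,\E\frac{|x|^4}{s^2-|x|^2-\ii s^{4/3}} .
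\end{equation}
Our main result is as follows.

\begin{thm}\label{main}
Let $H_N$ be a Wigner matrix.
\begin{itemize}
\item Sufficient condition: if \eqref{crit} holds, then $\widehat L_N=2+o(N^{-2/3}\log N)$ is a centering and $H_N$ has a Tracy--Widom edge at $\widehat L_N$. The vector in \eqref{edge} is asymptotically independent of $r_N$.
\item Necessary condition: if \eqref{crit} fails, then there is no centering at which $H_N$ has a Tracy--Widom edge.
\item Position of the edge: $H_N$ has a Tracy--Widom edge at $2$ if and only if $\lim_{s\to\infty}\Theta(s)=0$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $H_N$ be a Wigner matrix.
\begin{enumerate}
\item If $|x|$ has a density comparable to $t^{-1-\alpha}$ for large $t$, then $H_N$ has a Tracy--Widom edge at $2$ if and only if $\alpha>10/3$.
\item If $s^{10/3}\p(|x|>s)\to0$, then $H_N$ has a Tracy--Widom edge at $2$ along a set of $N$ of natural density one.
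\item If $s^4\p(|x|>s)\to c\in[0,\infty)$, then $H_N$ has a Tracy--Widom edge at $2$, and
$$\lim_{N\to\infty}\p\big(N^{2/3}(\lambda_{N-j+1}-2)\le y_j,\ 1\le j\le k\big)=e^{-c/2}F_{\beta,k}(y_1,\dots,y_k).$$
\end{enumerate}
\end{cor}

\begin{rem}
For $c=0$, part (3) is the sufficient condition of \cite{LY}. For $c>0$, it resolves the atom found in \cite{Di}. The exceptional set in part (2) cannot be dropped. Indeed, a law with $\p(|x|=2^k)=2^{-4k}$ for large $k$ violates \eqref{crit}, although it has finite moments of every order below four.
\end{rem}

A Tracy--Widom edge implies vague convergence of the rescaled eigenvalues to the Airy process, a property which makes no reference to $r$. The next theorem shows that the exponent $10/3$ is critical for this weaker property too.

\begin{thm}\label{unlabelled}
Assume that $\Lambda$ is bounded, as it is for $\alpha=10/3$ in Corollary \ref{cor}(1). Then $\sum_j\delta_{N^{2/3}(\lambda_j-\widehat L_N)}$ converges in distribution, for the vague topology, to the Airy$_\beta$ process if and only if \eqref{crit} holds. If \eqref{crit} fails, changing $\widehat L_N$ by $O(N^{-2/3})$ does not restore the convergence.
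\end{thm}

\begin{rem}
Theorem \ref{main} has no hypothesis on the tail. We expect that the boundedness of $\Lambda$ is also unnecessary in Theorem \ref{unlabelled}, but we do not prove this. Nor do we identify the statistics near $2$ when \eqref{crit} fails.
\end{rem}

The proof rests on three observations.

1. An entry with $|h_{ij}|=\theta$ acts as a pair of spikes $\pm\theta$, as in \cite{BBP,LY}. A spike is critical when $|\theta-1|=O(N^{-1/3})$ \cite{BBaP,P,KY}, and $\Lambda(\sqrt N)/2$ is essentially the expected number of entries in such a window. To prove necessity, we plant one entry just above $\sqrt N$, or just below it, and show that the two matrices cannot have different numbers of outliers with probability close to one. This requires no local law.

2. For sufficiency, there are too many spikes for the finite-rank argument of \cite{LY}. We instead add the rows containing large entries one or two at a time, and move a \emph{real} spectral parameter so that the Stieltjes transform is nearly a martingale. This is a discrete version of the method of characteristics for Dyson Brownian motion (see \cite{HL}). The effect of adding ordinary rows on the edge was studied in \cite{Hu,BCEHK}, in the latter also by martingales. The conditioning on the positions of the large entries follows \cite{LY,A}.

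3. The matrix without these rows has entries with fourth moment of order up to $N^{-5/3-c}$, outside the range of the comparison theorem of \cite{LY}. We apply the Green function comparison method of \cite{EYY} to compactly supported functions of the Stieltjes transform and of the argument of the determinant. The compact support makes an a priori rigidity estimate unnecessary. Related comparisons for the log-determinant appear in \cite{JKOP}.

Sections \ref{sec:not} and \ref{sec:tools} contain the notations and the tools, including two new technical theorems. Section \ref{sec:main} derives the results above from them. The technical theorems are proved in Sections \ref{sec:rows} and \ref{sec:comp}.

\section{Notations}\label{sec:not}

The letters $C,c$ denote positive constants independent of $N$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. Besides the operator norm $\|T\|$, we use the trace norm $\|T\|_\trn$, the Hilbert--Schmidt norm $\|T\|_\HS$, and
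$$\|T\|_\dg:=\Big(\sum_j|T_{jj}|^{3/2}\Big)^{2/3}\le\|T\|_\trn .$$

\begin{defn}[Green function and counting function]
For a Hermitian matrix $A$, let $G(z)=(A-z)^{-1}$ and $m(z)=N^{-1}\tr G(z)$. Let $\N(A,E)$ be the number of eigenvalues of $A$ larger than $E$. The Stieltjes transform $m_{sc}$ of the semicircle law is the solution of $1+zm_{sc}+m_{sc}^2=0$ with $|m_{sc}|\le1$.
\end{defn}

\begin{defn}[Truncated Wigner matrix]\label{def:trunc}
Fix $C_0>0$ and $0<c_0\le1/4$. A truncated Wigner matrix is an $N\times N$ Hermitian matrix $W$ whose entries $w_{ij}$, $i\le j$, are independent and centered, with laws that may depend on $N$, and satisfy $|w_{ij}|\le N^{-c_0}$, $\E w_{ii}^2\le C_0/N$ and
$$\E|w_{ij}|^2=N^{-1},\qquad\E|w_{ij}|^3\le C_0N^{-3/2},\qquad \E|w_{ij}|^4\le N^{-5/3-c_0}\qquad(i\ne j).$$
Either $W$ is real ($\beta=1$), or $|\E w_{ij}^2|\le1/(2N)$ for $i\neq j$ ($\beta=2$).
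\end{defn}

\begin{defn}[Regular triple]\label{def:reg}
Let $A$ be a Hermitian matrix of any size, and let $E,\omega$ be real, with $E$ not an eigenvalue of $A$. The triple $(A,E,\omega)$ is \emph{$K$-regular}, for the normalization $N$, if
$$N^{1/3}|E+m(E)-\omega|\le K,\qquad N^{-4/3}\tr G(E)^2\le K,\qquad N^{-2/3}\|G(E)\|_\dg\le K .$$
\end{defn}

\begin{defn}[Distance to the critical size]
For $s\ge2$, let $u=(s-|x|)/s^{1/3}$ and
$$\Lambda^*(s):=\sup\big\{R^{-1}s^4\,\p(|u|\le R):\ 1\le R\le s^{2/3}/2\big\}.$$
When $s=\sqrt N$, we write $h=x/\sqrt N$, so that $u=N^{1/3}(1-|h|)$. We also set $u_{ij}=N^{1/3}(1-|h_{ij}|)$.
\end{defn}

A dyadic decomposition gives
\begin{equation}\label{dyadic}
s^4\,\E\big[(1+|u|)^{-q};\ |u|\le s^{2/3}/2\big]\le
\begin{cases}C_q\Lambda^*(s),&q>1,\\ C\Lambda^*(s)\log s,&q=1.\end{cases}
\end{equation}

\section{Tools}\label{sec:tools}

We first record the results that we take from the literature.

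\begin{lem}[Previous results]\label{lem:old}
Let $V$ be an $N\times N$ Hermitian matrix with independent centered entries $v_{ij}$, $i\le j$, such that $\E|v_{ij}|^2=1/N$ and $|v_{ij}|\le CN^{-1/2}$. Suppose that $V$ is real, or that $|\E v_{ij}^2|\le1/(2N)$ for $i\ne j$.
\begin{enumerate}
\item \textbf{Local law at the edge} \cite[Theorem 2.1]{EYY}: for fixed $y\in\mathbb R$ and $\e>0$, at $z=2+N^{-2/3}(y+\ii)$ we have $\max_{ij}|G_{ij}+\delta_{ij}|\le N^{-1/3+\e}$ with overwhelming probability.
\item \textbf{Edge universality} \cite[Theorem 2.7]{BEY}: the eigenvalues of $V$ satisfy \eqref{TW}.
\item \textbf{The Airy process} \cite{RRV,Vi}: each $a_j$ has a continuous distribution, and $a_j/j^{2/3}$ converges almost surely to a negative constant.
\end{enumerate}
\end{lem}

We will often use the inertia formula for Schur complements. If $G$ is the Green function of $A$ and $E$ is not an eigenvalue of $A$, then
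\begin{equation}\label{inertia}
\N\left(\begin{pmatrix}A&Y\\Y^*&D\end{pmatrix},E\right)=\N(A,E)+\N\big(D-E-Y^*G(E)Y,\,0\big).
\end{equation}
We also use the von Bahr--Esseen inequality \cite{vBE}: $\E|\sum\xi_k|^{3/2}\le C\sum\E|\xi_k|^{3/2}$ for martingale differences $\xi_k$.

\begin{lem}[Quadratic forms]\label{lem:quad}
Let $\y,\y'$ be independent vectors with independent centered coordinates of variance $1/N$. Let $T$ be a deterministic Hermitian matrix.
\begin{enumerate}
\item $\E|\y^*T\y'|^2=N^{-2}\|T\|_\HS^2$.
\item If $\E|y_l|^3\le C_0N^{-3/2}$ for all $l$, then
$$\|\y^*T\y\|_{L^{3/2}}\le CN^{-1}\|T\|_\trn,\qquad\|\y^*T\y-N^{-1}\tr T\|_{L^{3/2}}\le CN^{-1}(\|T\|_\HS+\|T\|_\dg).$$
\item If each $\sqrt N|y_l|$ has the law of $|x|$ and $T\ge0$, then $\p(\y^*T\y\ge c_*N^{-1}\tr T)\ge c_*$, where $c_*>0$ depends only on $\E|x|$.
\end{enumerate}
\end{lem}

\begin{lem}[Properties of $\Lambda$ and $\Theta$]\label{lem:tail}
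For $s\ge2$, the following hold.
\begin{enumerate}
\item $\p(|x|\ge s)\le Cs^{-10/3}\sup_{t\ge s}\Lambda(t)$ and $\Lambda^*(s)\le C\sup_{t\ge s/2}\Lambda(t)$.
\item $\Lambda(s)\le C\im\Theta(s)$ and $|\Theta'(s)|\le Cs^{-1/3}|\Theta(s)|$.
\item If $\p(|x|>s)=o(s^{-10/3})$, then $\im\Theta(s)\le C\Lambda^*(s)+o(1)$ and
$$|\Theta(s)|\le Cs^4\,\E\big[(1+|u|)^{-1};\ |u|\le s^{2/3}/2\big]+o(1)\le C\Lambda^*(s)\log s+o(1).$$
\end{enumerate}
\end{lem}

We postpone these two proofs to the end of the section. The next two theorems are the main technical results. The first treats the matrix from which the rows with large entries have been removed. The perturbation $M$ will be its mean, which is not negligible in operator norm.

\begin{thm}[Edge of a truncated matrix]\label{thm:trunc}
Let $W$ be a truncated Wigner matrix, let $M$ be a deterministic Hermitian matrix with $\|M\|_\trn\le N^{-2/3+1/10}$, and let $E_y=2+N^{-2/3}y$. The following hold uniformly in $W$ and $M$, for given $C_0,c_0$.
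\begin{enumerate}
\item For fixed $y_1,\dots,y_k$, the vector $(\N(W+M,E_{y_j}))_j$ converges in distribution to $(\#\{l:a_l>y_j\})_j$.
\item For all $y$ and $\e>0$, there is $K$ such that $(W+M,E_y,1)$ is $K$-regular with probability at least $1-\e$ for large $N$.
\item For every $\e>0$, there are $K$ and $y_0>0$ with the following property. For each fixed $y\ge y_0$ and large $N$, with probability at least $1-\e$, we have $\N(W+M,E_y)=0$ and $(W+M,E_y,1+N^{-1/3}\sqrt y)$ is $K$-regular.
\end{enumerate}
\end{thm}

The second theorem puts the rows back.

\begin{thm}[Adding rows]\label{thm:rows}
Let $A$ be a Hermitian matrix indexed by a disjoint union $I_0\cup I_1\cup\dots\cup I_p$, where $|I_k|\in\{1,2\}$ for $k\ge1$. Suppose that its entries are independent up to symmetry, and that:
\begin{itemize}
\item the block on $I_0$ is a deterministic matrix $A_0$;
\item the block on $I_k$, $k\ge1$, is $D_k+Z_k$, where $D_k$ is deterministic and Hermitian, and $Z_k$ is diagonal with $\E\|Z_k\|^2\le C_0/N$;
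\item all other entries are centered, with variance $1/N$ and third absolute moment at most $C_0N^{-3/2}$.
\end{itemize}
Let $(A_0,E_0,\omega)$ be $K$-regular, where $\omega$ is not an eigenvalue of any $D_k$. Put $B_k=N^{-1/3}(\omega-D_k)^{-1}$ and $b_k=\|B_k\|$. Then, with probability at least $1-C\sum_kb_k^{6/5}$,
$$\N(A,E)=\N(A_0,E_0)+\sum_k\N(D_k,\omega)\quad\text{whenever}\quad\Big|N^{2/3}(E-E_0)-\sum_k\tr B_k\Big|\le c .$$
The constants $C,c$ depend only on $K$ and $C_0$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Part (1) is a direct computation. For the first bound in (2), diagonalize $T$ and use Rosenthal's inequality, which gives $\E|\V^*\y|^3\le CN^{-3/2}$ for unit vectors $\V$. For the second, the off-diagonal part has second moment at most $2N^{-2}\|T\|_\HS^2$, and the von Bahr--Esseen inequality applies to the diagonal part.

For (3), symmetrization and Khintchine's inequality give
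$$\sqrt N\,\E|\V^*\y|\ge c\,\E\Big(N\sum_l|v_l|^2|y_l|^2\Big)^{1/2}\ge c\,\E|x|$$
for every unit vector $\V$. By the Paley--Zygmund inequality, $\p(N|\V^*\y|^2\ge c)\ge c$ for some $c>0$. Write $T=\sum_lt_l\V_l\V_l^*$. The variable $\sum_lt_l\one(N|\V_l^*\y|^2\ge c)$ is at most $\tr T$ and has mean at least $c\tr T$. It is therefore at least $(c/2)\tr T$ with probability at least $c/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
For (1), cover $[t,2t]$ by $O(t^{2/3})$ intervals of length $t^{1/3}$ and sum over dyadic $t$. The bound on $\Lambda^*$ follows from the same covering.

Put $d=s^2-|x|^2-\ii s^{4/3}$. Then $\im\Theta=s^{8/3}\E(|x|^4/|d|^2)$, and $|d|$ is comparable to $s^{4/3}(1+|u|)$ when $|u|\le s^{2/3}/2$. This gives the first bound in (2). Differentiation gives $|\Theta'|\le Cs^{-1}|\Theta|+Cs^{-1/3}\im\Theta$, which is the second.

Finally, the region $|u|>s^{2/3}/2$ contributes to $|\Theta|$ at most
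$$Cs^{-2/3}\E\big[|x|^4;|x|\le s/2\big]+Cs^{4/3}\E\big[|x|^2;|x|\ge3s/2\big].$$
This is $o(1)$ under the assumption of (3), and \eqref{dyadic} completes the proof.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We begin with the necessary condition.

\begin{proof}[Proof of Theorem \ref{main}: Necessary condition]
Suppose that $H_N$ has a Tracy--Widom edge at a centering $L_N$, and write $E_N(y)=L_N+N^{-2/3}y$. For fixed $y<y'$, Definition \ref{def:edge} gives
\begin{equation}\label{gap}
\liminf_{N\to\infty}\p\big(\N(H_N,E)=r_N\text{ for all }E\in[E_N(y),E_N(y')]\big)\ge1-\p(a_1\ge y).
\end{equation}

\emph{Step 1: Very short intervals.} We claim that
\begin{equation}\label{cells}
N^2\,\p\big(\sqrt N<|x|\le\sqrt{N+1}\big)\to0 .
\end{equation}
Realize $\sqrt NH_N$ as a corner of $\sqrt{N+1}H_{N+1}$. Since $L_N$ is a centering, there is $C$ such that $\sqrt{N+1}E_{N+1}(y)\le\sqrt NE_N(y+C)$ for large $N$. By interlacing,
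$$\N(H_{N+1},E_{N+1}(y))\ge\N(H_N,E_N(y+C)).$$
Letting $y$ be large in \eqref{gap}, we get $\p(r_{N+1}\ge r_N)\to1$. Since $\E|x|^2<\infty$, with probability $1-o(1)$ no off-diagonal entry of the last row of $H_{N+1}$ exceeds $1$ in modulus. Hence, with probability $1-o(1)$, no $|x_{ij}|$ with $i<j\le N$ lies in $(\sqrt N,\sqrt{N+1}]$. This is \eqref{cells}.

\emph{Step 2: Planting an entry.} Suppose that $\Lambda(s_k)\ge c$ along a sequence $s_k\to\infty$. By \eqref{cells}, for large $k$ we can choose an integer $N=N_k$ such that both intervals
$$J_-=[s_k,\sqrt N],\qquad J_+=(\sqrt N,s_k+s_k^{1/3}]$$
satisfy $N^2\p(|x|\in J_\pm)\ge c/3$. We work along this sequence of $N$.

Choose a pair $i<j$ uniformly. Let $H^\pm$ be obtained from $H_N$ by replacing $h_{ij}$ with an independent variable $h^\pm$, distributed as $x/\sqrt N$ conditioned on $|x|\in J_\pm$. Then $|h^+|-|h^-|\le N^{-1/3}$. Let $n_\pm$ be the binomial number of entries of $\sqrt NH_N$ above the diagonal with modulus in $J_\pm$. Its mean is bounded below, so for every set $\mathcal A$ of matrices,
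\begin{equation}\label{contig}
\p(H^\pm\in\mathcal A)=\frac{\E[n_\pm;H_N\in\mathcal A]}{\E n_\pm}\le C\,\p(H_N\in\mathcal A)^{1/2}.
\end{equation}

Let $A$ be the common minor of $H^\pm$ without the indices $i,j$. It has the law of $(1-2/N)^{1/2}H_{N-2}$. Let $r'$ be the corresponding copy of $r_{N-2}$. By \eqref{cells} and $\E|x|^2<\infty$, the values of $r$ for $H^-$ and $H^+$ are $r'$ and $r'+1$ with probability $1-o(1)$.

Fix a large $y$, and put $E=E_N(y)$ and $E'=E_N(2y)$. By \eqref{edge}, \eqref{gap}, \eqref{contig} and Lemma \ref{lem:old}(3), the following hold for large $N$ with probability at least $1-\e(y)$, where $\e(y)\to0$ as $y\to\infty$:
\begin{enumerate}
\item[(a)] $A$ has no eigenvalue in $[E_N(y-2),E_N(2y+2)]$, and at least $y^{5/4}$ eigenvalues in $[E_N(-y),E]$;
\item[(b)] $\N(H^-,E)=\N(A,E)$ and $\N(H^+,E')=\N(A,E')+1$.
\end{enumerate}

\emph{Step 3: The contradiction.} Let $G$ be the Green function of $A$, and let $E_N(\ell_l)$ be the eigenvalues of $A$. Under (a), $G(E')-G(E)$ is positive definite, and
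$$\mathcal D:=N^{-2/3}\tr\big(G(E')-G(E)\big)=\sum_l\frac{y}{(\ell_l-y)(\ell_l-2y)}\ge\frac{y^{1/4}}6 .$$
Each summand is at least $(\ell_l-y)^{-2}$ and at least $(\ell_l-2y)^{-2}$. Therefore
\begin{equation}\label{HSgap}
\tr G(E)^2\le N^{4/3}\mathcal D,\qquad \tr G(E')^2\le N^{4/3}\mathcal D .
\end{equation}

Let $Y=(\y_1,\y_2)$ consist of the columns $i,j$ of $H_N$ without the rows $i,j$. Define the $2\times2$ matrix $\Pi=E-\mathrm{diag}(h_{ii},h_{jj})+Y^*G(E)Y$, and define $\Pi'$ in the same way at $E'$. By (b) and \eqref{inertia}, the diagonal entries of $\Pi$ are nonnegative and
$$\Pi_{11}\Pi_{22}\ge|h^--\Pi_{12}|^2,\qquad\Pi'_{11}\Pi'_{22}\le|h^+-\Pi'_{12}|^2 .$$
Put $\Delta_a=\y_a^*(G(E')-G(E))\y_a\ge0$. Since $\Pi'_{aa}\ge\Pi_{aa}+\Delta_a$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{contra}
\sqrt{\Delta_1\Delta_2}\le\sqrt{\Pi'_{11}\Pi'_{22}}-\sqrt{\Pi_{11}\Pi_{22}}\le N^{-1/3}+|\Pi_{12}|+|\Pi'_{12}| .
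\end{equation}

Now condition on $i,j$ and on a matrix $A$ satisfying (a). By Lemma \ref{lem:quad}(3), the left side of \eqref{contra} is at least $c_*N^{-1/3}\mathcal D$ with probability at least $c_*^2$. By Lemma \ref{lem:quad}(1) and \eqref{HSgap}, the right side is at most $N^{-1/3}(1+C\sqrt{\mathcal D})$ with probability at least $1-c_*^2/2$, where $C$ depends only on $c_*$. For large $y$, the inequality \eqref{contra}, and hence (b), thus fails with conditional probability at least $c_*^2/2$. This contradicts $\e(y)\to0$.
\end{proof}

We turn to the sufficient condition. Steps 1--3 below use only
\begin{equation}\label{tailO}
\p(|x|>s)=O(s^{-10/3}),
\end{equation}
and they will be used again for Theorem \ref{unlabelled}. We write $\Lambda^*=\Lambda^*(\sqrt N)$ and $\Theta=\Theta(\sqrt N)$.

\begin{proof}[Proof of Theorem \ref{main}: Sufficient condition]
By Lemma \ref{lem:tail}, the condition \eqref{crit} implies \eqref{tailO}, $\Lambda^*\to0$ and $\Theta=o(\log N)$. The bound on $\Theta'$ then shows that $\widehat L_N$ is a centering.

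\emph{Step 1: The large entries.} Put $t=N^{49/100}$, and call $x_{ij}$ \emph{large} if $|x_{ij}|>t$. By \eqref{tailO}, $\E|x|^3<\infty$ and
\begin{equation}\label{moments}
\begin{gathered}
\p(|x|>t)\le CN^{-49/30},\qquad|\E[x;|x|>t]|\le CN^{-343/300},\\
\tau:=\E[|x|^2;|x|>t]\le CN^{-49/75},\qquad\E[|x|^4;|x|\le t]\le CN^{1/3-1/150}.
\end{gathered}
\end{equation}
The expected numbers of large off-diagonal and diagonal entries are $O(N^{11/30})$ and $O(N^{1/50})$. The probability that some row has two large entries is $O(N^{-4/15})$.

Let $S$ be the set of rows with a large entry. Let $\F$ be generated by the positions and values of the large entries. With probability $1-o(1)$, the following $\F$-measurable event holds, and we restrict ourselves to it: $|S|\le N^{3/8}$, no row has two large entries, and the large diagonal entries number at most $N^{1/10}$ and satisfy $|h_{ii}|\le1/2$. Then $S$ splits into blocks $I_k$. A block is either a pair $\{i,j\}$ with $x_{ij}$ large, or a singleton $\{i\}$ with $x_{ii}$ large. In these two cases we set, respectively,
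$$D_k=\begin{pmatrix}0&h_{ij}\\h_{ji}&0\end{pmatrix},\qquad D_k=h_{ii}.$$

Given $\F$, the other entries are independent, with their original laws conditioned on $|x_{ij}|\le t$. The off-diagonal $x_{ij}$ then have variance $\sigma^2=1-\tau+O(N^{-1})$. Let
\begin{equation}\label{kappa}
n=N-|S|,\qquad\kappa=\sigma\sqrt{n/N}=1-\frac\tau2-\frac{|S|}{2N}+O(N^{-1})=1+O(N^{-5/8}).
\end{equation}
The off-diagonal entries of $H/\kappa$ that are not large have conditional variance $1/n$.

Their conditional mean is $O(N^{-493/300})$, and that of the diagonal entries that are not large is $O(N^{-99/100})$. We subtract these means on the diagonal and in the rows and columns indexed by $S$, and call the resulting matrix $A$. Using the Hilbert--Schmidt norm for the off-diagonal part, we find
\begin{equation}\label{HA}
\|H/\kappa-A\|\le N^{-9/10}.
\end{equation}
The block of $A$ on the complement of $S$ is $A_0=W+M$. By \eqref{moments}, $W$ is a truncated Wigner matrix of size $n$ with $c_0=1/200$. The matrix $M$ is zero on the diagonal and constant above it.

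The strictly upper triangular matrix of ones is a sum of $O(\log N)$ matrices of trace norm at most $N$, as one sees by splitting it dyadically into rectangles. Hence $\|M\|_\trn\le CN^{-193/300}\log N$. Thus, given $\F$, Theorem \ref{thm:trunc} applies to $A_0$ with $n$ in place of $N$.

\emph{Step 2: Adding the rows.} Fix $y\in\mathbb R$ and $\gamma\ge0$. Put $E_y=2+n^{-2/3}y$ and $\omega_0=1+N^{-1/3}\gamma$, and define
\begin{align*}
\Sigma(\gamma)&=N^{-1/3}\sum_k\big(\tr(\omega_0-D_k)^{-1}-|I_k|\big),\\
Q(\gamma)&=\sum_{i<j}|u_{ij}+\gamma|^{-6/5}\,\one(|u_{ij}|\le N^{1/3}/2).
\end{align*}
Condition on $\F$ and $A_0$, and suppose that $(A_0,E_y,1+n^{-1/3}\gamma)$ is $K$-regular for the normalization $n$. By \eqref{kappa}, $(A_0,E_y,\omega_0/\kappa)$ is $(K+1)$-regular. We apply Theorem \ref{thm:rows} to $A$, with normalization $n$, blocks $D_k/\kappa$ and $\omega=\omega_0/\kappa$.

A pair $\{i,j\}$ has $b_k\le C/|u_{ij}+\gamma|$, and a singleton has $b_k\le CN^{-1/3}$. Therefore
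$$\sum_kb_k^{6/5}\le CQ(\gamma)+CN^{3/8-2/5}.$$
We may assume that this sum is at most $1$, so that $\sum_kb_k\le|S|^{1/6}$. By \eqref{kappa},
\begin{align*}
\kappa\Big(E_y+n^{-2/3}\sum_k\tr B_k\Big)&=\kappa E_y+\frac{\sigma^2}N\sum_k\tr(\omega_0-D_k)^{-1}\\
&=2-\tau+N^{-2/3}\big(y+\Sigma(\gamma)+o(1)\big).
\end{align*}
Together with \eqref{HA}, this gives the following. With conditional probability at least $1-C_KQ(\gamma)-o(1)$,
\begin{equation}\label{count}
\N(H,E)=\N(A_0,E_y)+\#\{i<j:u_{ij}<-\gamma\}
\end{equation}
for all $E$ with $|N^{2/3}(E-2+\tau)-y-\Sigma(\gamma)|\le c_K$.

\emph{Step 3: The shift.} Define
$$\Sigma^*=N^{-1/3}\sum_{i<j}\frac{2|h_{ij}|^2}{1-|h_{ij}|^2}\,\one\big(|x_{ij}|>t,\ |u_{ij}|>1\big).$$
If no $|u_{ij}|$ with $i<j$ is at most $1$, then $\Sigma(0)=\Sigma^*+o(1)$, the error coming from the singletons. We claim that
\begin{equation}\label{shift}
\operatorname{Var}\Sigma^*\le C\Lambda^*+o(1),\qquad\big|\E\Sigma^*-N^{2/3}\tau-\re\Theta\big|\le C\Lambda^*+o(1).
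\end{equation}
By \eqref{tailO}, $\E\min(|h|^4,1)=O(N^{-5/3})$. So the range $|u|>N^{1/3}/2$ contributes $O(N^{-1/3})$ to the variance. The remaining range contributes $O(\Lambda^*)$ by \eqref{dyadic}.

For the mean, note that $N^{2/3}\tau=N^{5/3}\E[|h|^2;|x|>t]$. Hence
$$\E\Sigma^*-N^{2/3}\tau=N^{5/3}\,\E\Big[\frac{|h|^4}{1-|h|^2};\ |x|>t,\ |u|>1\Big]+O(\Lambda^*)+o(1).$$
On the other hand, $\Theta=N^{5/3}\E[|h|^4/(1-|h|^2-\ii N^{-1/3})]$. Here $\{|x|\le t\}$ contributes $O(N^{-1/150})$ by \eqref{moments}, and $\{|u|\le1\}$ contributes $O(\Lambda^*)$. Elsewhere, dropping $\ii N^{-1/3}$ changes the real part by at most
$$N\,\E\big[|h|^4|1-|h|^2|^{-3};\ |u|>1\big]\le C\Lambda^*+O(N^{-2/3}).$$
This proves \eqref{shift}.

\emph{Step 4: Conclusion.} Let $N\to\infty$ along any sequence on which $\Lambda^*\to0$. With probability $1-o(1)$, no $|u_{ij}|$ with $i<j$ is at most $1$. By \eqref{dyadic} and \eqref{shift}, both $Q(0)$ and $\Sigma(0)-N^{2/3}\tau-\re\Theta$ tend to zero in probability. Use \eqref{count} with $\gamma=0$, and Theorem \ref{thm:trunc}(2). For each fixed $y$, we obtain
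\begin{equation}\label{final}
\p\big(\N(H,\widehat L_N+N^{-2/3}y)=r+\N(A_0,E_y)\big)\to1 .
\end{equation}
In particular, $\lambda_{N-r+1}>\widehat L_N+N^{-2/3}y$ with probability $1-o(1)$. Moreover, $\lambda_{N-r-j+1}\le E$ is equivalent to $\N(H,E)-r\le j-1$. So \eqref{edge} follows from \eqref{final} and Theorem \ref{thm:trunc}(1). That theorem applies conditionally on $\F$, and $r$ is $\F$-measurable, which gives the asymptotic independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: Position of the edge]
If $\Theta(s)\to0$, then \eqref{crit} holds by Lemma \ref{lem:tail}(2), and $\widehat L_N=2+o(N^{-2/3})$. Conversely, a Tracy--Widom edge at $2$ implies \eqref{crit}, and hence a Tracy--Widom edge at $\widehat L_N$. Comparing the two limits gives $\re\Theta(\sqrt N)\to0$, while $\im\Theta(\sqrt N)\to0$ by Lemma \ref{lem:tail}(3). The bound on $\Theta'$ extends the convergence to real $s$.
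\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), $\Lambda(s)$ is comparable to $s^{10/3-\alpha}$. So \eqref{crit} fails if $\alpha\le10/3$, and $\Theta(s)\to0$ by Lemma \ref{lem:tail} if $\alpha>10/3$.

For (2), let $s\in[R,2R]$ with $R$ large. Let $\nu$ be the law of $|x|$ restricted to $[R/2,3R]$, which has mass $o(R^{-10/3})$. Then $\Lambda^*(s)$ is at most $CR^{13/3}$ times the Hardy--Littlewood maximal function of $\nu$ at $s$. Up to $o(1)$, $|\Theta(s)|$ is at most $CR^{4/3}$ times the maximal Cauchy transform, at $s^2$, of a measure of mass $o(R^{2/3})$, namely the image of $v^4\nu(dv)$ under $v\mapsto v^2$. Both maximal operators are of weak type $(1,1)$ \cite{St}. Thus, for each $\e>0$, the set where one of these two upper bounds exceeds $\e$ has measure $o(R)$ in $[R,2R]$.

If $\Lambda^*(\sqrt N)>\e$, then the first upper bound exceeds $c\e$ on all of $[\sqrt N,\sqrt{N+1}]$. The same holds for $|\Theta|$ by Lemma \ref{lem:tail}(2). Hence $\Lambda^*(\sqrt N)+|\Theta(\sqrt N)|\to0$ along a set of density one, and Step 4 above applies.

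In (3), $\Lambda(s)\le s^4[\p(|x|>s-1)-\p(|x|>s+s^{1/3})]\to0$. Since $s^4\p(|x|\ge s/2)$ is bounded, Lemma \ref{lem:tail}(3) gives $|\Theta(s)|\le C(R\Lambda^*(s)+1/R)+o(1)$ for each fixed $R\ge1$. So $\Theta(s)\to0$. Finally, $\p(r=0)\to e^{-c/2}$, and on $\{r\ge1\}$ the eigenvalue $\lambda_N$ is an outlier. The limit follows from the asymptotic independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unlabelled}]
If \eqref{crit} holds, the convergence follows from Theorem \ref{main}. Suppose instead that $\Lambda(s_k)\ge c$ with $s_k\to\infty$. As $\Lambda$ is bounded, \eqref{tailO} holds, $\Lambda^*$ is bounded, and each unit interval in $\{|u|\le N^{1/3}/2\}$ has probability $O(N^{-2})$.

Let $R\ge1$ and $\gamma>R+2$ be constants, and take $N=\lfloor(s_k-2\gamma s_k^{1/3})^2\rfloor$. For large $k$, we have $N^2\p(|u+2\gamma|\le2)\ge c/2$. Let $\mathcal A\in\F$ be the event that no $u_{ij}$ with $i<j$ is within distance $R$ of $-\gamma$ or $-3\gamma$. Then $\p(\mathcal A)\ge e^{-CR}$, and the entries remain independent given $\mathcal A$. Consequently,
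$$\p\big(\text{some }u_{ij}\in(-3\gamma,-\gamma)\,\big|\,\mathcal A\big)\ge c_1,\qquad\E\big[Q(\gamma)+Q(3\gamma)\,\big|\,\mathcal A\big]\le CR^{-1/5},$$
with $c_1,C$ independent of $R$ and $\gamma$.

Take $K,y_0$ from Theorem \ref{thm:trunc}(3) with $\e=c_1/10$. Then fix $R$ so large that $C_KCR^{-1/5}\le c_1/10$. For $\gamma^2\ge y_0$, apply \eqref{count} with the parameters $(\gamma^2,\gamma)$ and $(9\gamma^2,3\gamma)$, and subtract. With probability at least $c_1e^{-CR}/2$, the event $\mathcal A$ holds and $H$ has an eigenvalue $\lambda$ with
$$\gamma^2+\Sigma(\gamma)\le N^{2/3}(\lambda-2+\tau)\le9\gamma^2+\Sigma(3\gamma).$$

On $\mathcal A$, up to an error tending to zero in probability, $\Sigma(\gamma)-\Sigma^*$ is the sum over the large off-diagonal entries of
$$\frac{\one(|u_{ij}+\gamma|>1)}{u_{ij}+\gamma}-\frac{\one(|u_{ij}|>1)}{u_{ij}} .$$
The expected sum of the absolute values of these terms is $O(\log\gamma)$. The same holds with $3\gamma$ in place of $\gamma$. By \eqref{shift}, outside an event of probability $O(\gamma^{-1}\log\gamma)$, both $\Sigma(\gamma)$ and $\Sigma(3\gamma)$ are therefore within $\gamma$ of $N^{2/3}\tau+\re\Theta$ on $\mathcal A$.

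So, for every large $\gamma$, there is a sequence of $N$ along which some $N^{2/3}(\lambda_j-\widehat L_N)$ lies in $[\gamma^2/2,10\gamma^2]$ with probability at least $c_1e^{-CR}/4$. Since $\p(a_1\ge\gamma^2/4)\to0$ as $\gamma\to\infty$, this excludes convergence to the Airy process, also after a bounded translation.
\end{proof}

\section{Proof of Theorem \ref{thm:rows}}\label{sec:rows}

The basic idea is that adding the $k$-th block changes the Stieltjes transform, to first order and in conditional mean, by a translation of its argument. We move the energy by the same amount, which leaves a martingale.

We may assume that $\sum_kb_k^{6/5}\le1$. We order the blocks so that $b_1\ge b_2\ge\cdots$. Then
\begin{equation}\label{partial}
1+\sum_{l\le k}b_l\le2b_k^{-1/5}.
\end{equation}
Let $A_k$ be the block of $A$ on $I_0\cup\dots\cup I_k$, with Green function $G_k$, and write
$$A_k=\begin{pmatrix}A_{k-1}&Y_k\\Y_k^*&D_k+Z_k\end{pmatrix},\qquad\delta_k=\tr B_k,\qquad E_k=E_{k-1}+N^{-2/3}\delta_k .$$
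With $z=E_k+N^{-2/3}\zeta$, define
$$f_k(\zeta)=N^{1/3}\big(z+N^{-1}\tr G_k(z)-\omega\big),\qquad d_k=N^{-2/3}\|G_k(E_k)\|_\dg .$$
Note that $f_k'(0)=N^{-1/3}+N^{-4/3}\tr G_k(E_k)^2$. With $z=E_{k-1}+N^{-2/3}\zeta$, define also
$$\Sm_k(\zeta)=N^{1/3}\big(z+Y_k^*G_{k-1}(z)Y_k-Z_k-\omega\big),\qquad U_k=\tr\Sm_k'(0),\qquad\chi_k=1+\|\Sm_k(0)\|+U_k .$$
The matrix $\Sm_k'(0)=N^{-1/3}(1+Y_k^*G_{k-1}(E_{k-1})^2Y_k)$ is positive definite.

Put $4\rho=(K+2)^{-1/2}$. Let $\Omega_k$ be the event that, for all $1\le l\le k$,
$$b_l\chi_l\le\rho/4,\qquad|f_l(0)-f_0(0)|\le1,\qquad|f_l'(0)-f_0'(0)|\le1 .$$
It is determined by $A_k$. On $\Omega_k$ we have $f_k'(0)\le K+2$, so
\begin{equation}\label{dist}
\operatorname{dist}(E_k,\operatorname{spec}A_k)\ge4\rho N^{-2/3}.
\end{equation}

\emph{Step 1: Adding one block.} Suppose that $\Omega_{k-1}$ holds and $b_k\chi_k\le\rho/4$. By \eqref{dist}, on the disc $|\zeta|\le2\rho$ we have $|f_{k-1}|\le C$, $\|\Sm_k'\|\le4U_k$ and $\|\Sm_k\|\le2\chi_k$. In particular $\|B_k\Sm_k\|\le1/2$ there, and $|\delta_k|\le\rho/2$. The Schur complement of $z-A_{k-1}$ in $z-A_k$ is
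\begin{equation}\label{schur}
\omega-D_k+N^{-1/3}\Sm_k(\zeta)=(\omega-D_k)\big(1+B_k\Sm_k(\zeta)\big).
\end{equation}
At $\zeta=\delta_k$, this matrix is Hermitian, and it stays invertible when $\Sm_k$ is multiplied by any number in $[0,1]$. So it has the inertia of $\omega-D_k$. By \eqref{inertia} and \eqref{dist},
\begin{equation}\label{onecount}
\N(A_k,E_k)=\N(A_{k-1},E_{k-1})+\N(D_k,\omega).
\end{equation}

Taking the logarithmic derivative of $\det(z-A_k)$ and using \eqref{schur}, we get
$$f_k(\zeta-\delta_k)=f_{k-1}(\zeta)-\partial_\zeta\log\det\big(1+B_k\Sm_k(\zeta)\big).$$
On the disc, $\log\det(1+B_k\Sm_k)=\tr B_k\Sm_k+O(b_k^2\chi_k^2)$, with an analytic error term. Cauchy's estimates and Taylor's formula at $\zeta=\delta_k$ give, for $j=0,1$,
\begin{equation}\label{incr}
f_k^{(j)}(0)-f_{k-1}^{(j)}(0)=\xi_{k,j}+O(b_k^2\chi_k^2),\qquad\xi_{k,j}:=\tr B_k\big(f_{k-1}^{(j+1)}(0)-\Sm_k^{(j+1)}(0)\big).
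\end{equation}

Next we bound $d_k$. By \eqref{dist}, $\|G_{k-1}(E_k)-G_{k-1}(E_{k-1})\|_\trn\le CN^{2/3}b_k$. The inverse of \eqref{schur} has norm at most $2N^{1/3}b_k$. By the block inversion formula,
$$\|G_k(E_k)-G_{k-1}(E_k)\oplus0\|_\trn\le2N^{1/3}b_k\big(|I_k|+\|G_{k-1}(E_k)Y_k\|_\HS^2\big)\le8N^{2/3}b_kU_k .$$
Therefore
\begin{equation}\label{dincr}
d_k\le d_{k-1}+Cb_k(1+U_k).
\end{equation}

\emph{Step 2: Moment bounds.} Condition on $A_{k-1}$, on the event $\Omega_{k-1}$. For a fixed matrix $T$, the mean of $Y_k^*TY_k$ is $N^{-1}\tr T$ times the identity. Hence $\xi_{k,j}$ has conditional mean zero. We have $\tr|G_{k-1}(E_{k-1})|^q\le CN^{2q/3}$ for $q=2,3$. So Lemma \ref{lem:quad} gives the conditional bounds
\begin{equation}\label{cond}
\|U_k\|_{L^{3/2}}\le C,\qquad\|\xi_{k,j}\|_{L^{3/2}}\le Cb_k,\qquad\|\chi_k\|_{L^{3/2}}\le C(1+d_{k-1}).
\end{equation}
By \eqref{dincr}, Minkowski's inequality and \eqref{partial}, the unconditional norm of $d_{k-1}$ satisfies $\|\one_{\Omega_{k-1}}d_{k-1}\|_{L^{3/2}}\le Cb_k^{-1/5}$. Consequently,
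\begin{equation}\label{chi}
\E\big[(b_k\chi_k)^{3/2};\Omega_{k-1}\big]\le Cb_k^{6/5}.
\end{equation}

\emph{Step 3: Summation.} Suppose that $\Omega_p$ fails, and consider the first $k$ for which $\Omega_k$ fails. By \eqref{incr}, one of the following events occurs:
\begin{gather*}
\max_k\one_{\Omega_{k-1}}b_k\chi_k>\rho/4,\qquad\sum_k\one_{\Omega_{k-1}}b_k^2\chi_k^2\ge c,\\
\max_{j,k}\Big|\sum_{l\le k}\one_{\Omega_{l-1}}\xi_{l,j}\Big|\ge1/2 .
\end{gather*}
Each has probability at most $C\sum_kb_k^{6/5}$. For the first, this follows from \eqref{chi}. For the second, it follows from \eqref{chi} and the subadditivity of $v\mapsto v^{3/4}$. For the third, we use \eqref{cond} and the inequalities of Doob and von Bahr--Esseen.

On $\Omega_p$, the theorem follows by summing \eqref{onecount} and using \eqref{dist} with $k=p$. \qed

\section{Proof of Theorem \ref{thm:trunc}}\label{sec:comp}

We compare $W$ with a matrix to which Lemma \ref{lem:old} applies, and then add $M$. For an $N\times N$ Hermitian matrix with eigenvalues $2+N^{-2/3}\ell_j$, and for $z=2+N^{-2/3}\zeta$, define
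$$g(\zeta)=N^{1/3}(1+m(z))=N^{1/3}+\sum_j\frac1{\ell_j-\zeta},\qquad\psi(\zeta)=\frac1\pi\sum_j\arg(\zeta-\ell_j)-\frac{N^{1/3}}\pi\im\zeta .$$
In $\psi$, we take $\im\zeta>0$ and arguments in $(0,\pi)$. Apply the inequality $0\le\phi-\sin\phi\cos\phi\le\frac\pi2\sin^2\phi$, valid on $[0,\pi/2]$, to $\phi=\arctan(\eta/|y-\ell_j|)$, and sum over $j$. This gives the deterministic bound
\begin{equation}\label{psi}
\big|\psi(y+\ii\eta)-\#\{j:\ell_j>y\}\big|\le\eta\,|g(y+\ii\eta)| .
\end{equation}

We need only a weak form of the local law. For real matrices it is contained in \cite{EKYY1,HKM}. We recall the standard argument, which covers both symmetry classes.

\begin{lem}\label{lem:weak}
Let $W$ be a truncated Wigner matrix and $\e>0$. With overwhelming probability, $\max_{ij}|G_{ij}(z)-\delta_{ij}m_{sc}(z)|\le1/10$ for all $z=E+\ii\eta$ with $|E|\le N$ and $N^{-1+\e}\le\eta\le2$.
\end{lem}

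\begin{proof}
Let $G^{(i)}$ be the Green function of the minor without the index $i$. Put $\Gamma=\max_{ab}|G_{ab}|$ and $\Gamma_i=1\vee\max_{ab}|G^{(i)}_{ab}|$. By the Ward identity, $N^{-1}\sum_k|G^{(i)}_{kj}|^2\le N^{-\e}\Gamma_i$. The moment bounds for linear and quadratic forms in \cite[Section 3]{HKM}, and a net in $z$, give $\delta>0$ such that, with overwhelming probability, for all $i\neq j$ and all $z$,
$$\Big|\sum_kw_{ik}G^{(i)}_{kj}\Big|+\Big|\sum_{k,l}w_{ik}G^{(i)}_{kl}w_{li}-\frac1N\tr G^{(i)}\Big|\le N^{-2\delta}\Gamma_i .$$
We may take $2\delta<\min(\e,c_0)$.

Suppose that $\Gamma\le3$. The identity $G^{(i)}_{ab}=G_{ab}+G_{ai}\sum_kw_{ik}G^{(i)}_{kb}$ gives $\Gamma_i\le4$. The Schur complement formula and interlacing then give
$$G_{ij}=O(N^{-2\delta})\quad(i\ne j),\qquad1+(z+m)G_{ii}=O(N^{-2\delta}).$$
Averaging over $i$, we get $(m-m_{sc})(m-1/m_{sc})=O(N^{-2\delta})$.

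Fix $E$ and decrease $\eta$ from $2$, where $\Gamma\le1/2$. The distance $|z^2-4|^{1/2}$ between the two roots decreases. By continuity, $m=m_{sc}+O(N^{-\delta})$ as long as $\Gamma\le3$. Since $|z+m_{sc}|\ge1$, also $G_{ii}=m_{sc}+O(N^{-\delta})$. So $\Gamma\le2$, and the argument continues down to $\eta=N^{-1+\e}$.
\end{proof}

By the resolvent identity, on the event of Lemma \ref{lem:weak} the bound
\begin{equation}\label{unif}
\max_{ab}|G_{ab}(z)|\le2
\end{equation}
remains true when any one entry $w_{ij}$, together with $w_{ji}$, is changed to an arbitrary value of modulus at most $N^{-c_0}$. The same type of stability holds for Lemma \ref{lem:old}(1), with values of size $O(N^{-1/2})$. In the expectations below, all integrands are polynomially bounded, so we may ignore the complements of events of overwhelming probability.

We write $\nabla$ for the derivative in the real and imaginary parts of one entry $w_{ij}$. For a polynomial $f$ in the entries of $G$ and $G^*$, Taylor's formula gives the usual approximate integration by parts (compare \cite{LS}):
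\begin{equation}\label{stein}
\E[w_{ij}f]=\E[\partial_{ij}f]+O\big(\E|w_{ij}|^3\;\E\sup|\nabla^2f|\big).
\end{equation}
The supremum is over the values of the entry with modulus at most $\|w_{ij}\|_{L^\infty}$. The symbol $\partial_{ij}$ is the derivative in the matrix direction $N^{-1}(e_je_i^*+\varsigma_{ij}e_ie_j^*)$, where $\varsigma_{ij}=N\E w_{ij}^2-\delta_{ij}=O(1)$.

\begin{lem}\label{lem:ref}
There is a matrix $V$ as in Lemma \ref{lem:old}, with the same $\beta$ as $W$, whose off-diagonal entries have the same mixed moments up to order three as those of $W$. For fixed $\zeta=y+\ii$, it satisfies
\begin{equation}\label{loop}
\limsup_{N\to\infty}\E\min_\pm\big|g(\zeta)\pm\sqrt\zeta\big|^2\le C,
\end{equation}
with $C$ independent of $y$.
\end{lem}

\begin{proof}
Let the diagonal entries of $V$ be $\pm N^{-1/2}$ with equal probabilities. For a given positive variance and bounded third moment, there is a bounded centered two-point law with these moments. This settles the real case.

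In the complex case, view $\sqrt Nw_{ij}$ as a vector in $\mathbb R^2$. Its covariance matrix is at least $1/4$. Its third moment tensor can be written as $\sum_{l=1}^4t_l\V_l^{\otimes3}$, with four fixed pairwise non-parallel unit vectors $\V_l$ and bounded $t_l$. Take $\sum_l\xi_l\V_l$, where the $\xi_l$ are independent centered two-point variables with variance $1/16$ and third moment $t_l$. Then add an independent bounded symmetric vector with the missing covariance.

To prove \eqref{loop}, let $P=1+zm+m^2=N^{-2/3}(g^2+\zeta m)$. Since $1+zm=N^{-1}\sum_{ij}v_{ij}G_{ji}$, formula \eqref{stein} gives
\begin{equation}\label{P2}
\E|P|^2=-\frac1{N^2}\sum_{ij}\varsigma_{ij}\E\big[G_{ji}^2\bar P\big]+\frac1N\sum_{ij}\E\big[G_{ji}\,\partial_{ij}\bar P\big]+\mathcal R .
\end{equation}

We first bound the remainder $\mathcal R$, using Lemma \ref{lem:old}(1). Up to factors $N^{C\e}$, we have $|z+2m|\le N^{-1/3}$ and $|P|\le N^{-2/3}$. The Ward identity gives $|(G^2)_{ab}|\le N^{1/3}$, so $|\nabla m|+|\nabla^2m|\le N^{-2/3}$ and $|\nabla P|+|\nabla^2P|\le N^{-1}$. For $i\ne j$, each term of $\nabla^2G_{ji}$ contains an off-diagonal entry of $G$. Hence $|\nabla^2(G_{ji}\bar P)|\le N^{-1}$ for $i\neq j$, and it is at most $N^{-2/3}$ for $i=j$. Altogether, $\mathcal R=O(N^{-3/2+C\e})=o(N^{-4/3})$.

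Next, $\|G\|_\HS^2=N^{4/3}\im g$ and $\|G^2\|_\HS\le N^{2/3}\|G\|_\HS$. So the first term of \eqref{P2} is at most $N^{-2/3}\E|g||P|$. The second is at most
$$2N^{-3}\E\big[|z+2m|\,\|G\|_\HS\|G^2\|_\HS\big]\le CN^{-4/3}\E(1+|g|^2).$$
Since $N^{2/3}P=g^2-\zeta+o(1)$ in $L^2$, we obtain for large $N$
$$\E|g^2-\zeta|^2\le C(1+\E|g|^2)\le C\big(|\zeta|+\E|g^2-\zeta|\big),$$
with an absolute constant. Thus $\E|g^2-\zeta|^2\le C|\zeta|$. Since $\max_\pm|g\pm\sqrt\zeta|\ge|\zeta|^{1/2}$, this proves \eqref{loop}.
\end{proof}

\begin{lem}[Green function comparison]\label{lem:comp}
Fix $\zeta_1,\dots,\zeta_k$ in the upper half-plane, and a smooth compactly supported function $F$ on $(\mathbb C\times\mathbb R)^k$. Then the expectations of $F\big((g(\zeta_l),\psi(\zeta_l))_{l\le k}\big)$ for $W$ and for $V$ differ by $o(1)$.
\end{lem}

\begin{proof}
Replace the entries of $W$ by those of $V$, one at a time. Every intermediate matrix is a truncated Wigner matrix, possibly with a larger $C_0$. So \eqref{unif} holds for it, uniformly in the value of the entry being replaced.

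Taking $z=\lambda+\ii N^{-1+\e}$ in \eqref{unif}, for an eigenvalue $\lambda$, shows that every coordinate of a normalized eigenvector has squared modulus at most $2N^{-1+\e}$. At $z=2+N^{-2/3}\zeta_l$, it follows that
$$\max_{ab}|(G-G^*)_{ab}|\le2\max_a\im G_{aa}\le4N^{-1/3+\e}\im g(\zeta_l).$$
By the Ward identity, $\max_{ab}|(G^2)_{ab}|\le CN^{1/3+\e}\im g(\zeta_l)$.

Let $\Delta$ be a Hermitian matrix with bounded entries, supported on $(i,j)$ and $(j,i)$. Up to constants, the derivatives of order $q\ge1$ of $g$ and $\psi$ in the direction $\Delta$ are
$$N^{-2/3}\tr\big(G^2\Delta(G\Delta)^{q-1}\big),\qquad\tr\big((G\Delta)^q-(G^*\Delta)^q\big).$$
The second expression telescopes into terms with a factor $G-G^*$. Hence both are $O(N^{-1/3+\e}\im g(\zeta_l))$.

On the support of $F$, each $g(\zeta_l)$ is bounded. Therefore the derivatives of orders $1$ to $4$ of the composite function, with respect to the entry, are $O(N^{-1/3+\e})$ uniformly in its value.

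We expand to order three in an off-diagonal entry, and to order one in a diagonal entry. The polynomial terms have the same expectation for $W$ and $V$. The remainders sum to at most
$$CN^{-1/3+\e}\big(N^2\cdot N^{-5/3-c_0}+N\cdot N^{-1}\big),$$
which is $o(1)$ if $\e<c_0$.
\end{proof}

The last lemma will be used to add $M$.

\begin{lem}\label{lem:iso}
Let $\eta=N^{-1/5}$, and let $\V$ be a deterministic unit vector. The Green function of $W$ satisfies $|\E\,\V^*G(2+\ii\eta)\V|\le C$.
\end{lem}

\begin{proof}
Write $z=2+\ii\eta$ and $G_{\V\V}=\V^*G\V$. Apply \eqref{stein} to the identity $1+zG_{\V\V}=\sum_{ij}\bar v_iw_{ij}(G\V)_j$. By \eqref{unif} and the resolvent identity, $\sup|\nabla^2(G\V)_j|\le C(|(G\V)_i|+|(G\V)_j|)$. Since $\|G\V\|\le1/\eta$, the remainders sum to $O(N^{-1/2}\eta^{-1})$. The terms containing $\varsigma_{ij}$ sum to at most $CN^{-1}\|G\|_\HS\|G\V\|\le CN^{-1/2}\eta^{-2}$. Therefore
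$$1+\E\big[(z+m)G_{\V\V}\big]=O(N^{-1/2}\eta^{-2}).$$

Changing one row and column changes $m$ by $O(1/(N\eta))$. Exposing the rows in turn gives $\operatorname{Var}m\le C/(N\eta^2)$. So $m$ can be replaced by $\E m$, with an error of the same order. Finally, $|z+\E m|\ge1/2$ by Lemma \ref{lem:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trunc}]
It suffices to treat an arbitrary sequence of matrices $W,M$. We first take $M=0$. By \eqref{loop} and Lemma \ref{lem:comp}, $g(\ii)$ is tight for both $V$ and $W$. If $\zeta$ lies in a bounded set and at distance at least $\rho>0$ from all $\ell_j$, then
\begin{equation}\label{move}
\sum_j\Big|\frac1{\ell_j-\zeta}-\frac1{\ell_j-\ii}\Big|+\sum_j\frac1{|\ell_j-\zeta|^2}\le C_\rho\im g(\ii).
\end{equation}

\emph{Part (1).} Fix nonnegative integers $n_1,\dots,n_k$, and put $\zeta_l=y_l+\ii\eta$. Choose $0\le F\le1$ equal to $1$ when $|\psi(\zeta_l)-n_l|\le1/10$ and $\eta|g(\zeta_l)|\le1/10$ for all $l$, and vanishing unless all these quantities are below $1/3$. By \eqref{psi}, $F$ is at most the indicator that $\#\{j:\ell_j>y_l\}=n_l$ for all $l$.

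For $V$, Lemma \ref{lem:old} and \eqref{move} show that $\max_l\eta|g(\zeta_l)|\le1/10$ with probability tending to one, as $N\to\infty$ and then $\eta\to0$. On that event, $F$ equals the indicator. Lemma \ref{lem:comp} now gives
$$\liminf_{N\to\infty}\p\big(\N(W,E_{y_l})=n_l\ \text{for all }l\big)\ge\p\big(\#\{j:a_j>y_l\}=n_l\ \text{for all }l\big).$$
The right sides sum to one over all $(n_l)$, so (1) follows.

\emph{Part (2).} By (1), the distance from $y$ to the $\ell_j$ is bounded below in probability. By \eqref{move}, the quantities
$$g(y),\qquad N^{-4/3}\tr G(E_y)^2,\qquad N^{-2/3}\|G(E_y)-G(2+\ii N^{-2/3})\|_\trn$$
are tight. By Lemma \ref{lem:weak}, $\|G(2+\ii N^{-2/3})\|_\dg\le2N^{2/3}$. This proves (2).

\emph{Part (3).} Choose $y_0$ and $K_0$ such that, with probability at least $1-\e/3$, all $\ell_j$ are below $y_0$ and $(W,E_{y_0},1)$ is $K_0$-regular. On this event, as $y\ge y_0$ increases, $g(y)$ increases, while $\tr G(E_y)^2$ and every $|G_{jj}(E_y)|$ decrease. Moreover, $|g(y+\ii)-g(y)|\le g'(y)\le K_0$.

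By \eqref{loop} and Lemma \ref{lem:comp}, there is $K_1$ independent of $y$ such that, after discarding an event of probability at most $\e/3$, we have $\min_\pm|g(y)\pm\sqrt y|\le K_1$. If $|g(y)+\sqrt y|\le K_1$, then $g(y)\ge g(y_0)\ge-K_0-1$ forces $\sqrt y\le K_0+K_1+1$. In either case, $|g(y)-\sqrt y|$ is bounded independently of $y$. This proves (3).

\emph{Adding $M$.} Let $G=(W-E_y)^{-1}$, so that $N^{-2/3}\|G\|$ is tight. For a unit vector $\V$ and $\eta=N^{-1/5}$, splitting the spectrum at distance $\eta$ from $2$ gives
$$\V^*|G|\V\le\frac2\eta+2\eta\,\|G\|\im\V^*(W-2-\ii\eta)^{-1}\V .$$
Apply this to the eigenvectors of $M$, and use Lemma \ref{lem:iso} and $\|M\|_\trn\le N^{-2/3+1/10}$. We find that $\tr(|M||G|)\to0$ in probability. Hence $T=|G|^{1/2}M|G|^{1/2}$ satisfies $\|T\|_\trn\to0$ in probability.

For $0\le\theta\le1$, we have
$$W+\theta M-E_y=|G|^{-1/2}\big(\operatorname{sgn}G+\theta T\big)|G|^{-1/2}.$$
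If $\|T\|_\trn\le1/2$, all these matrices are invertible. Then $\N(W+M,E_y)=\N(W,E_y)$, and
$$\|(W+M-E_y)^{-1}-G\|_\trn\le2\|G\|\,\|T\|_\trn .$$
The right side is $o(N^{2/3})$ in probability. So the three quantities in Definition \ref{def:reg} change by $o(1)$ in probability, and (1)--(3) hold for $W+M$.
\end{proof}

\end{document}
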